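\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\vep}{\varepsilon}

\title[Gaps between squarefree numbers]{Mixing and Lebesgue spectrum
for the gaps between squarefree numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that distant gaps between consecutive squarefree numbers
are asymptotically independent. The sequence of gaps is generic for a
zero entropy automorphism which is mixing of all orders and has
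countable Lebesgue spectrum, and the covariance of two gaps lying $n$
places apart is $O(n^{-3/8+\vep})$. Gaps between $\B$-free numbers
are also studied.
\end{abstract}

\maketitle

\section{Introduction}
Let $\B$ be an infinite set of pairwise coprime integers greater than
one with $\sum_{b\in\B}1/b<\infty$. A natural number is called
\emph{$\B$-free} if it has no divisor in $\B$. The basic example, in
which $\B$ consists of the squares of primes, is that of squarefree
numbers. Mirsky \cite{Mi} computed the frequencies of their finite
patterns. The resulting dynamical system was described by Sarnak
\cite{Sa} and by Cellarosi and Sinai \cite{Ce-Si}, and for general
$\B$ by El Abdalaoui, Lema\'nczyk and de la Rue.

Let $\PP$ be the Haar measure of $Y=\prod_{b\in\B}\Z/b\Z$ and let
$Ty=y+(1,1,\ldots)$. For $j\in\Z$ put $\eta_j(y)=1$ if $y_b+j\neq0$
for every $b\in\B$, and $\eta_j(y)=0$ otherwise.

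\begin{proposition}[\cite{Ab-Le-Ru}]\label{mirsky}
The indicator of the $\B$-free numbers is a generic point for the
distribution of the process $(\eta_j)$. The map
$y\mapsto(\eta_j(y))_{j\in\Z}$ is an isomorphism between the ergodic
rotation $(Y,\PP,T)$ and this process.
\end{proposition}

Thus the squarefree numbers have discrete spectrum, and correlations
between them do not decay with distance. This description does not say
what happens when time is measured by the index. Let $s_1<s_2<\cdots$
be the $\B$-free numbers and let $d_n=s_{n+1}-s_n$. The sequence
$(d_n)$ is generic for an ergodic automorphism $S$, which we call the
\emph{gap automorphism}. The problem considered here is whether $S$ is
mixing, and what its spectrum is. It is the counterpart of a question
of Athreya and Cheung \cite{At-Ch} about the map generating the gaps
between Farey fractions, for which Cheung and Quas \cite{Ch-Qu} proved
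weak mixing.

For squarefree numbers, moments of a single gap were studied by
Erd\H os \cite{Er} and Hooley \cite{Ho}. Hall \cite{Ha} found the
variance of the number of squarefree integers in a short interval, and
Gorodetsky, Mangerel and Rodgers \cite{Go-Ma-Ro} proved a central limit
theorem for it. In ergodic theory it is known that every aperiodic
ergodic automorphism induces, on a suitably constructed set, a mixing
automorphism \cite{Fr-Or}, one of Lebesgue maximal spectral type
\cite{Ru}, and one with countable Lebesgue spectrum \cite{Ab-Fa-Th}.
These constructions give no information about a set prescribed in
advance. We are not aware of a printed statement of the problem for
squarefree numbers, nor of a proof that $S$ is even weakly mixing.

We will prove that for squarefree numbers, and more generally for
$k$-free numbers, $S$ is mixing of all orders and has countable
Lebesgue spectrum (see Theorem~\ref{main}). In the squarefree case the
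covariances of gaps decay polynomially (see Theorem~\ref{cov}). For
general $\B$ the results are expressed in terms of
\[\tau(H)=H\sum_{b\in\B,\ b\geq H}\frac1b .\]
The gap automorphism is always weakly mixing (Theorem~\ref{wm}). It is
mixing of all orders if $\tau(H)\to\infty$ (Theorem~\ref{mix}), and it
has countable Lebesgue spectrum if $\tau(H)/\log H\to\infty$
(Theorem~\ref{leb}). Some hypothesis is needed, because $S$ is rigid
for very lacunary $\B$ (Remark~\ref{rigid}). We do not claim that these
two conditions are necessary.

The proofs rest on comparing orbit segments which agree at both ends
and whose numbers of $\B$-free points differ by one. Return times
differing by one are a classical source of weak mixing, see Chacon
\cite{Ch} and Veech \cite{Ve}. In our setting such segments are
obtained by moving the residue class of a single large modulus. We show
that many of these moves can be made independently, so that the number
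of $\B$-free points in an interval contains a binomial summand. This is
a form of the Bernoulli part decomposition of McDonald \cite{Mc}. The
passage to mixing of higher orders follows the scheme of Marcus
\cite{Ma}. Infinite multiplicity is detected by functions with thin
supports and almost orthogonal orbits, an idea used for flows by Fayad,
Forni and Kanigowski \cite{Fa-Fo-Ka}.

Along the way we obtain that $n$ and $s_n$ are independently
distributed in residue classes, and that the Mertens function is even
on a set of natural density $1/2$ (see Corollary~\ref{equi}).

\section{Preliminaries}
\subsection{Mixing and spectrum}\label{spec}
Let $S$ be an automorphism of a standard probability space $(A,\nu)$.
It is \emph{mixing of all orders} if for every $r\geq1$ and all
$F_0,\ldots,F_r\in L^\infty(\nu)$
\begin{equation}\label{multi}
\int\prod_{i=0}^rF_i\circ S^{n_i}\,d\nu\to\prod_{i=0}^r\int F_i\,d\nu
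\quad\text{as }\min_i\,(n_{i+1}-n_i)\to\infty.
\end{equation}
Denote by $\T$ the unit circle and write $e(\alpha)=e^{2\pi i\alpha}$.
For $F,G\in L^2(\nu)$ the \emph{spectral measure} $\sigma_{F,G}$ on
$\T$ is given by
$\int w^n\,d\sigma_{F,G}(w)=\langle F\circ S^n,G\rangle$.

Suppose that $\sigma_{F,F}$ is absolutely continuous for every $F$ of
zero mean. By the spectral theorem the space of such functions is a
direct integral $\int^\oplus_\T\mathcal H_\zeta\,d\zeta$ on which $S$
acts as multiplication by $\zeta$. The densities of the measures
$\sigma_{F_i,F_j}$ on $\T\setminus\{1\}$ form, at almost every $\zeta$,
the Gram matrix of a system of vectors in $\mathcal H_\zeta$. We say
that $S$ has \emph{countable Lebesgue spectrum} if, in addition,
$\dim\mathcal H_\zeta=\infty$ for almost every $\zeta$.

\subsection{The gap automorphism}\label{gapaut}
We say that $b\in\B$ \emph{removes} the point $j\in\Z$ if $y_b+j=0$ in
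$\Z/b\Z$, and that $j$ \emph{survives} if $\eta_j(y)=1$. Put
\[A=\{\eta_0=1\},\qquad \rho=\PP(A)=\prod_{b\in\B}(1-1/b)>0,\qquad
\nu=\PP(\,\cdot\mid A).\]
The gap automorphism $S:(A,\nu)\to(A,\nu)$ is the first return map of
$T$ to $A$. It is ergodic, and by Abramov's formula it has zero
entropy. For $H\geq0$ let
\[Q_H=\eta_0+\cdots+\eta_{H-1}.\]
Then
\begin{equation}\label{clock}
T^Hy=S^{Q_H(y)}y\quad\text{whenever }y\in A\text{ and }T^Hy\in A.
\end{equation}

For $y\in A$ let $\cdots<t_{-1}<t_0=0<t_1<\cdots$ be the surviving
points and let $g_n=t_{n+1}-t_n=g_0\circ S^n$. The gaps $g_n$ determine
all the $\eta_j$, so by Proposition~\ref{mirsky} they generate the
$\sigma$-algebra of $A$. Prescribing $g_0,\ldots,g_l$ is the same as
prescribing a finite block of $(\eta_j)$. Since $s_N/N\to1/\rho$, the
same proposition shows that every finite block occurs in $(d_n)$ with
frequency equal to its probability for $(g_n)$. In this sense $(d_n)$
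is generic for $S$.

\subsection{Two sieve estimates}
All intervals below are intervals of integers. Note that
$\tau(H)=o(H)$.

\begin{lemma}\label{sieve}
Let $C\geq1$. If an interval $I$ is long enough then, for every
$y\in Y$, at least $\rho|I|/2$ points of $I$ are not removed by any
$b<C|I|$.
\end{lemma}
\begin{proof}
Choose $K$ with $(1+C)\sum_{b>K}1/b<\rho/4$. By the Chinese remainder
theorem the moduli $b\leq K$ leave at least
$\rho|I|-\prod_{b\leq K}b$ points. A modulus with $K<b<C|I|$ removes
at most $|I|/b+1\leq(1+C)|I|/b$ points.
\end{proof}

\begin{lemma}\label{tail}
For all large $H$ we have $\PP(Q_H<\rho H/4)\leq e^{-\rho H/8}$.
\end{lemma}
\begin{proof}
A modulus $b\geq H$ removes one point of $[0,H)$ with probability
$H/b$, and none otherwise. By independence, the number $N$ of those
which remove a point satisfies $\E e^N\leq e^{2\tau(H)}$. By
Lemma~\ref{sieve} with $C=1$,
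\[\PP(Q_H<\rho H/4)\leq\PP(N>\rho H/4)\leq e^{2\tau(H)-\rho H/4}.\qedhere\]
\end{proof}

\section{Perturbation of the sieve}
In this section we show that the number of surviving points in an
interval $I$ remains random when everything that happens around $I$ is
known.

\begin{proposition}\label{key}
For every $0<\theta\leq1$ there are $c>0$ and $H_0$ with the following
property. Let $I\subset J$ be intervals with $|I|\geq\theta|J|$ and
$|J|\geq H_0$, and put $\tau=\tau(2|J|)$. Then a $\PP$-distributed
point $y$ can be defined on a probability space carrying a
sub-$\sigma$-algebra $\G$ and $\G$-measurable integer variables
$X',Z\geq0$ such that
\begin{itemize}
\item[(i)] $y_b$ for $b<2|J|$ and $\eta_j$ for $j\in J\setminus I$ are
$\G$-measurable;
\item[(ii)] conditionally on $\G$, the variable
$\sum_{j\in I}\eta_j-X'$ is binomial with parameters $Z$ and $1/2$;
\item[(iii)] $\PP(Z<c\tau)\leq3e^{-c\tau}$.
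\end{itemize}
\end{proposition}

\begin{proof}
Call $b\in\B$ \emph{small} if $b<2|J|$ and \emph{large} otherwise. For
small $b$ choose $y_b$ uniformly. For large $b$ choose a fair bit
$\vep_b\in\{0,1\}$ and an element $u_b\in J\cup\{*\}$ with
$\PP(u_b=j)=2/b$ for each $j\in J$. If $\vep_b=1$ and $u_b\in J$, put
$y_b=-u_b$. Otherwise choose $y_b$ uniformly among the classes for
which $b$ removes no point of $J$. All these choices are independent.
Each point of $J$ is then removed by a large $b$ with probability
$1/b$, so $y_b$ is uniform and $y$ has distribution $\PP$.

Let $D$ be the set of points of $I$ not removed by small moduli. A
point $j\in D$ is called \emph{free} if $u_b=j$ for exactly one large
$b$, and this $b$ is called its \emph{owner}. Let $Z$ be the number of
free points. Let $\G$ be generated by the small coordinates, all the
$u_b$, and the bits $\vep_b$ of those $b$ which are not owners. The set
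of owners does not depend on the bits. Hence, given $\G$, the bits of
the owners are independent and fair.

If $j\in J$ is not free then no $b$ with $u_b=j$ is an owner, so
$\eta_j$ is $\G$-measurable. If $j$ is free with owner $b$ then
$\eta_j=1-\vep_b$. This proves (i) and (ii), where $X'$ is the number
of surviving points of $I$ which are not free.

To prove (iii), fix the small coordinates. Put
$\beta=\sum_{b\text{ large}}1/b=\tau/(2|J|)$. If $H_0$ is large then
$\beta\leq1/128$, and $|D|\geq\rho\theta|J|/2$ by Lemma~\ref{sieve}
with $C=2/\theta$. The number $U$ of large $b$ with $u_b\in D$ is a
sum of independent Bernoulli variables, with mean
\[\mu=2|D|\beta\geq\rho\theta\tau/2.\]
By Chernoff's inequalities, $\PP(U<\mu/2)\leq e^{-\mu/8}$ and
$\PP(U>2\mu)\leq e^{-\mu/3}$.

Reveal the $u_b$ in increasing order of $b$. Call $b$ a
\emph{repetition} if the earlier variables have hit at most $2\mu$
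points of $D$ and $u_b$ is one of these points. Given the past, this
has probability at most $4\mu/b$. So the number $R$ of repetitions
satisfies
\[\E e^R\leq\exp\bigl(4(e-1)\mu\beta\bigr)\leq e^{\mu/16},\]
and $\PP(R>\mu/8)\leq e^{-\mu/16}$. If $U\leq2\mu$ then exactly $U-R$
points of $D$ are hit, and at most $R$ of them are hit more than once.
Hence $Z\geq U-2R$ in this case. It follows that
$\PP(Z<\mu/4)\leq3e^{-\mu/16}$, and (iii) holds with
$c=\rho\theta/32$.
\end{proof}

\begin{lemma}\label{fourier}
There are $c_1>0$ and $H_1$ such that for $H\geq H_1$, for every
complex $z$ with $|z|\leq1$, and for every function $\Phi$ of
$\eta_0$, $\eta_H$ and $(y_b)_{b\leq H}$ with $|\Phi|\leq1$,
\[\bigl|\E\,\Phi z^{Q_H}\bigr|\leq
4\exp\bigl(-c_1|1-z|^2\,\tau(2H+2)\bigr).\]
\end{lemma}
\begin{proof}
Apply Proposition~\ref{key} to $J=[0,H]$ and $I=[1,H-1]$ with
$\theta=1/2$. The functions $\Phi$ and $\eta_0$ are $\G$-measurable, so
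\[\bigl|\E\,\Phi z^{Q_H}\bigr|\leq\E\Bigl|\frac{1+z}2\Bigr|^Z
\leq\Bigl|\frac{1+z}2\Bigr|^{c\tau}+3e^{-c\tau}.\]
Since $|1+z|^2+|1-z|^2\leq4$, we have
$|1+z|/2\leq\exp(-|1-z|^2/8)$. Thus we can take $c_1=c/8$.
\end{proof}

\begin{lemma}\label{shift}
Suppose that $\tau(H)\to\infty$ and let $0<\theta<1$. Then
\[\int\Phi\cdot\Psi\circ S^m\,d\nu-\int\Phi\cdot\Psi\circ S^{m+1}\,d\nu
\to0\quad\text{as }M\to\infty,\]
uniformly over $\theta M\leq m\leq M$, over functions $\Phi$ of
$g_{-M},\ldots,g_{-1}$ and over functions $\Psi$ of
$g_0,\ldots,g_{M-1}$ with $|\Phi|,|\Psi|\leq1$.
\end{lemma}
\begin{proof}
Put $L=\lceil16M/\rho\rceil$, $I=[1,m-1]$ and $J=[-L,m+L-1]$. For
large $M$ the ratio $|I|/|J|$ is bounded below in terms of $\theta$
and $\rho$. Let $E$ be the set of $y\in A$ for which both $[-L,-1]$
and $[m,m+L-1]$ contain at least $4M$ surviving points. It is
determined by $(\eta_j)_{j\in J\setminus I}$, and $\nu(E)\to1$ by
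Lemma~\ref{tail}.

Let $X=\sum_{j\in I}\eta_j$, so that $0\leq X\leq m-1$. Let
$w_1<w_2<\cdots$ be the surviving points of $[m,\infty)$. On $A$ we
have $t_n=w_{n-X}$ for $n>X$. Hence for $m'\in\{m,m+1\}$ the function
$\Psi\circ S^{m'}$ is read from $w_{m'-X},\ldots,w_{m'-X+M}$. These
indices lie in $[1,2M+1]$, so on $E$ the points belong to $J$. On $E$
the points $t_{-M},\ldots,t_0$, which determine $\Phi$, belong to $J$
too. Therefore there is a single function $h$ with $|h|\leq1$ such that
\[1_E\cdot\Phi\cdot\Psi\circ S^{m'}
=h\bigl((\eta_j)_{j\in J\setminus I},\,m'-X\bigr)
\quad\text{for }m'=m,\,m+1.\]
Now condition on the $\sigma$-algebra $\G$ of Proposition~\ref{key}.
By unimodality, the $\ell^1$ distance between the binomial
distribution and its translate by one equals
$2\max_k2^{-Z}\binom Zk\leq2(Z+1)^{-1/2}$. So the two expectations
differ by at most $2\,\E(Z+1)^{-1/2}$, which tends to zero by (iii).
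\end{proof}

\section{Mixing properties}
\subsection{Weak mixing}
Here a single modulus is enough, and no assumption on $\tau$ is needed.
For $\zeta\in\T$ define a unitary operator on $L^2(Y,\PP)$ by
$V_\zeta f=\zeta^{\eta_0}\cdot f\circ T$. Thus
$V_\zeta^Hf=\zeta^{Q_H}\cdot f\circ T^H$.

\begin{theorem}\label{wm}
For $\zeta\neq1$ the operator $V_\zeta$ has no eigenfunctions. In
particular, $S$ is weakly mixing.
\end{theorem}
\begin{proof}
Suppose that $V_\zeta f=\omega f$ with $f\neq0$. As $T$ is ergodic, we
may assume that $|f|=1$. Then $\zeta^{Q_H}=\omega^Hf/(f\circ T^H)$.
Take $b\in\B$, put $H=\lfloor b/2\rfloor$, and let $v\in Y$ have the
coordinate $-H$ at $b$ and zero elsewhere. If $b\to\infty$ then
$v\to0$ in $Y$, and so
\begin{equation}\label{close}
\E\bigl|\zeta^{Q_H(y+v)}-\zeta^{Q_H(y)}\bigr|
\leq2\,\E|f(y+v)-f(y)|\to0.
\end{equation}
With probability at least $\rho H/b\geq\rho/3$ the modulus $b$ removes
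a point $j\in[0,H)$ which no other modulus removes. For $y+v$ it
removes the class of $j+H$ instead, and this class misses $[0,H)$. On
this event $Q_H(y+v)=Q_H(y)+1$, contrary to (\ref{close}).

Finally, let $\varphi\circ S=\bar\zeta\varphi$ with $\zeta\neq1$.
Define $f(y)$ to be the value of $\varphi$ at the first point of the
sequence $y,Ty,\ldots$ which lies in $A$. Then $V_\zeta f=f$, whence
$\varphi=0$.
\end{proof}

Denote by $Q(j)$ the number of $\B$-free integers in $[1,j]$.

\begin{corollary}\label{equi}
If $\zeta,\omega\in\T$ and $\zeta\neq1$ then
\[\frac1N\sum_{j\leq N}\omega^j\zeta^{Q(j)}\to0
\quad\text{and}\quad
\frac1N\sum_{n\leq N}\zeta^n\omega^{s_n}\to0 .\]
In particular, $Q(j)$ is uniformly distributed modulo every integer,
and the residue classes of $n$ and $s_n$ to any two moduli are
asymptotically independent. The Mertens function is even on a set of
density $1/2$.
\end{corollary}
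\begin{proof}
Let either $F=1$ and $a(j)=\omega^j\zeta^{Q(j-1)}$, or $F=\eta_0$ and
$a(j)$ be the same expression multiplied by the indicator of the
$\B$-free numbers. The modulus of $\sum_{H<L}a(j+H)$ depends only on
the pattern of $\B$-free numbers in $[j,j+L)$. Hence, by the
Cauchy--Schwarz inequality and Proposition~\ref{mirsky},
\[\limsup_{N\to\infty}\Bigl|\frac1N\sum_{j\leq N}a(j)\Bigr|^2
\leq\lim_{N\to\infty}\frac1N\sum_{j\leq N}
\Bigl|\frac1L\sum_{H=0}^{L-1}a(j+H)\Bigr|^2
=\Bigl\|\frac1L\sum_{H=0}^{L-1}(\omega V_\zeta)^HF\Bigr\|_2^2 .\]
By Theorem~\ref{wm} and the mean ergodic theorem the right side tends
to zero as $L\to\infty$. This gives both limits, since
$s_N\sim N/\rho$. For the last assertion, note that the Mertens
function at $j$ has the parity of the number of squarefree integers in
$[1,j]$.
\end{proof}

\begin{remark}\label{rigid}
Write $\B=\{b_1<b_2<\cdots\}$ and $N_k=b_1\cdots b_k$, and suppose that
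$N_k\sum_{i>k}1/b_i\to0$. With $\nu$-probability tending to one, no
$b_i$ with $i>k$ removes a point of $[0,N_k]$. On this event
$T^{N_k}y\in A$ and $Q_{N_k}(y)=n_k:=\prod_{i\leq k}(b_i-1)$, so
$S^{n_k}y=T^{N_k}y$ by (\ref{clock}). Since $T^{N_k}\to Id$, the
automorphism $S$ is rigid, and hence not mixing.
\end{remark}

\subsection{Mixing of all orders}
\begin{theorem}\label{mix}
If $\tau(H)\to\infty$ then $S$ is mixing of all orders.
\end{theorem}
\begin{proof}
We prove (\ref{multi}) by induction on $r$, the case $r=0$ being
trivial. By approximation we may assume that $|F_i|\leq1$ and that
each $F_i$ is a function of $g_{-K},\ldots,g_{K-1}$. Consider a
sequence of tuples $(n_0,\ldots,n_r)$ as in (\ref{multi}). Passing to a
subsequence, we may assume that the largest difference is always
$n_{l+1}-n_l$. Put $m=n_{l+1}-n_l-2K$ and
\[\Phi=\prod_{i\leq l}F_i\circ S^{n_i-n_l-K},\qquad
\Psi=\prod_{i>l}F_i\circ S^{n_i-n_{l+1}+K}.\]
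The left side of (\ref{multi}) equals $\int\Phi\cdot\Psi\circ S^md\nu$.
Lemma~\ref{shift}, with $M=2(n_r-n_0)$ and $\theta=1/(4r)$, shows that
for every fixed $L$
\begin{equation}\label{aver}
\int\Phi\cdot\Psi\circ S^m\,d\nu
=\int\Phi\cdot\Bigl(\frac1L\sum_{j=0}^{L-1}\Psi\circ S^j\Bigr)
\circ S^m\,d\nu+o(1).
\end{equation}
Each of $\Phi$ and $\Psi$ has at most $r$ factors. By the induction
hypothesis, $\int\Phi\,d\nu\to\prod_{i\leq l}\int F_i\,d\nu$ and
$\int\Psi\,d\nu\to a:=\prod_{i>l}\int F_i\,d\nu$. Applying it to the
functions $F_i\circ S^j\cdot\overline{F_i}$ we also get, for fixed $j$,
\[\langle\Psi\circ S^j,\Psi\rangle\to
\gamma(j):=\prod_{i>l}\langle F_i\circ S^j,F_i\rangle.\]
Consequently
\[\Bigl\|\frac1L\sum_{j=0}^{L-1}\Psi\circ S^j-a\Bigr\|_2^2\to
\frac1{L^2}\sum_{j,j'=0}^{L-1}\gamma(j-j')-|a|^2.\]
The right side tends to zero as $L\to\infty$. For $r=1$ this follows
from the ergodicity of $S$. For $r\geq2$ we already know that $S$ is
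mixing, so $\gamma(j)\to|a|^2$ as $|j|\to\infty$. Now (\ref{multi})
follows from (\ref{aver}).
\end{proof}

\section{Spectrum of the gap automorphism}
Throughout this section we assume that $\tau(H)/\log H\to\infty$.
Denote by $\mathcal D$ the space of functions $\eta_0f$ on $Y$, where
$f$ depends on finitely many coordinates. They vanish outside $A$ and
form a dense subspace of $L^2(\nu)$.

\begin{lemma}\label{density}
For $F,G\in\mathcal D$ the restriction of $\sigma_{F,G}$ to
$\T\setminus\{1\}$ has the continuous density
\[D_{F,G}(\zeta)=\langle F,G\rangle+\frac1\rho\sum_{H\geq1}
\Bigl(\E\bigl[F\circ T^H\cdot\overline G\,\bar\zeta^{Q_H}\bigr]
+\E\bigl[F\cdot\overline G\circ T^H\,\zeta^{Q_H}\bigr]\Bigr).\]
\end{lemma}
\begin{proof}
By (\ref{clock}), for $|z|<1$ and $y\in A$ we have
\[\sum_{n\geq1}z^nF(S^ny)=\sum_{H\geq1}z^{Q_H(y)}F(T^Hy).\]
The sum of the moduli of the terms is at most $\|F\|_\infty/(1-|z|)$,
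and the same holds for $\overline G$. Hence, for $0<r<1$, the Poisson
integral
\[\sum_{n\in\Z}r^{|n|}\zeta^{-n}\langle F\circ S^n,G\rangle\]
of $\sigma_{F,G}$ is given by the formula in the statement, with
$\bar\zeta$ and $\zeta$ replaced by $r\bar\zeta$ and $r\zeta$.

Let $\Gamma\subset\T\setminus\{1\}$ be compact. Then $|1-r\zeta|$ is
bounded away from zero for $\zeta\in\Gamma$ and $0\leq r\leq1$. By
Lemma~\ref{fourier} the $H$-th term of the series is $O(H^{-2})$,
uniformly in such $r$ and $\zeta$. So the Poisson integrals converge to
$D_{F,G}$ uniformly on $\Gamma$ as $r\to1$. As measures they converge
weakly to $\sigma_{F,G}$, which proves the lemma.
\end{proof}

\begin{lemma}\label{rank}
For every $R\geq1$ and every compact $\Gamma\subset\T\setminus\{1\}$
there are $F_1,\ldots,F_R\in\mathcal D$ such that the matrix
$[D_{F_i,F_j}(\zeta)]$ is invertible for all $\zeta\in\Gamma$.
\end{lemma}
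\begin{proof}
Fix $b_*\in\B$ with $b_*>R$. Take $K\in\B$ with $K>b_*$, let
$\B'=\{b\in\B:b\leq K,\ b\neq b_*\}$ and put $N=\prod_{b\in\B'}b$.
Note that $N\geq K$. For $1\leq i\leq R$ let $F_i$ be the indicator of
\[\{y\in A:\ y_{b_*}=i\text{ and }y_b=1\text{ for all }b\in\B'\}.\]
These sets are disjoint, and
\[\langle F_i,F_i\rangle=\frac1{\rho Nb_*}\prod_{b>K}
\Bigl(1-\frac1b\Bigr)\geq\frac1{Nb_*}.\]
The product $F_i\circ T^H\cdot F_j$ vanishes unless $N$ divides $H$.
For $H=lN$ with $l\geq1$ it is a function of $\eta_0$, $\eta_H$ and
$(y_b)_{b\leq H}$, so Lemma~\ref{fourier} applies. Put
$\delta=\min_\Gamma|1-\zeta|$. For large $K$ and all $\zeta\in\Gamma$
we get
\[\bigl|D_{F_i,F_j}(\zeta)-\langle F_i,F_j\rangle\bigr|
\leq\frac8\rho\sum_{l\geq1}\exp\bigl(-c_1\delta^2\tau(2lN+2)\bigr)
\leq\frac1{N^2}.\]
If moreover $N>Rb_*$, the matrix is strictly diagonally dominant, and
hence invertible.
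\end{proof}

\begin{theorem}\label{leb}
If $\tau(H)/\log H\to\infty$ then $S$ has countable Lebesgue spectrum.
\end{theorem}
\begin{proof}
The functions $F$ for which $\sigma_{F,F}$ is absolutely continuous on
$\T\setminus\{1\}$ form a closed subspace of $L^2(\nu)$. By
Lemma~\ref{density} it is the whole space. If $F$ has zero mean then
$\sigma_{F,F}(\{1\})=0$ by ergodicity. So we are in the situation of
Subsection~\ref{spec}. By Lemma~\ref{rank},
$\dim\mathcal H_\zeta\geq R$ for almost every $\zeta\in\Gamma$, and
both $R$ and $\Gamma$ are arbitrary.
\end{proof}

\section{Squarefree numbers}
Let $k\geq2$ and let $\B$ consist of the $k$-th powers of primes. By
Chebyshev's estimates, $\tau(H)\gg H^{1/k}/\log H$. Thus
Theorems~\ref{mix} and \ref{leb}, together with
Subsection~\ref{gapaut}, give our main result.

\begin{theorem}\label{main}
For every $k\geq2$ the sequence $(d_n)$ of gaps between consecutive
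$k$-free numbers is generic for a zero entropy automorphism which is
mixing of all orders and has countable Lebesgue spectrum. In
particular, for all $a_0,\ldots,a_r\in\N$ the natural densities below
exist and
\[\operatorname{dens}\{j:\ d_{j+n_0}=a_0,\ldots,d_{j+n_r}=a_r\}
\to\prod_{i=0}^r\operatorname{dens}\{j:\ d_j=a_i\}\]
as $\min_i(n_{i+1}-n_i)\to\infty$.\qed
\end{theorem}

From now on $k=2$, so $\rho=6/\pi^2$.

\begin{lemma}\label{var}
For $N\geq2$ we have $\int(t_N-N/\rho)^2\,d\nu\ll N^{1/2}\log N$.
\end{lemma}
\begin{proof}
We first recall why $\operatorname{Var}Q_H\ll H^{1/2}$ (see \cite{Ha}
for an asymptotic formula). For squarefree $q$ put
$w(q)=\prod_{p\nmid q}(1-2p^{-2})\in[0,1]$. Expanding the Euler
products we get
\[\E\,\eta_0\eta_h=\sum_{q^2\mid h}\frac{w(q)}{q^2},\qquad
\rho^2=\sum_q\frac{w(q)}{q^4},\]
with sums over squarefree $q$. Let $x_q$ be the fractional part of
$H/q^2$. There are $H^2/q^2+q^2x_q(1-x_q)$ pairs in $[0,H)^2$ whose
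difference is divisible by $q^2$. Therefore
\[\operatorname{Var}Q_H=\sum_qw(q)\,x_q(1-x_q)
\leq\sum_q\min(1,H/q^2)\ll H^{1/2}.\]

On $A$ the inequality $t_N>H$ is equivalent to $Q_H\circ T<N$. We use
this with $H=\lfloor N/\rho\pm u\rfloor$. For $2\leq u\leq4N/\rho$,
Chebyshev's inequality gives $\nu(|t_N-N/\rho|>u)\ll N^{1/2}u^{-2}$.
For $u>4N/\rho$ this probability is $O(e^{-\rho u/8})$ by
Lemma~\ref{tail}. It remains to integrate against $2u\,du$.
\end{proof}

\begin{theorem}\label{cov}
Let $(d_j)$ be the gaps between consecutive squarefree numbers. For
every $\vep>0$ and all $n\geq1$,
\[\lim_{N\to\infty}\frac1N\sum_{j\leq N}d_jd_{j+n}
=\frac{\pi^4}{36}+O_\vep\bigl(n^{-3/8+\vep}\bigr).\]
\end{theorem}
\begin{proof}
Hooley \cite{Ho} proved that $\sum_{j\leq N}d_j^3\ll N$. So the
products $d_jd_{j+n}$ are uniformly integrable, and by genericity the
limit equals $\int g_0g_n\,d\nu$. Let $\sigma$ be the spectral measure
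of $g_0-1/\rho$, regarded as a measure on $[-1/2,1/2)$. We have to
estimate
\[C(n)=\int g_0g_n\,d\nu-\rho^{-2}=\int e(n\alpha)\,d\sigma(\alpha).\]

We need two facts. First, almost every $y\in Y$ has a unique
representation $y=T^iy'$ with $y'\in A$ and $0\leq i<g_0(y')$. For
$n\geq1$ the number of $H\geq0$ with $Q_H(Ty)=n$ is then $g_n(y')$.
Integrating we obtain
\begin{equation}\label{palm}
C(n)+\rho^{-2}=\frac1\rho\sum_{H\geq0}\PP(Q_H=n)\qquad(n\geq1).
\end{equation}
Second, $t_N-N/\rho$ is the $N$-th ergodic sum of $g_0-1/\rho$, and
$|\sum_{j<N}e(j\alpha)|\geq2N/\pi$ for $|\alpha|\leq1/(2N)$. Hence
Lemma~\ref{var} gives
$\sigma([-\delta,\delta])\ll\delta^{3/2}\log(1/\delta)$ for
$0<\delta\leq1/2$. As $\cos^{2L}\pi\alpha\leq e^{-4L\alpha^2}$, a
dyadic decomposition yields
\begin{equation}\label{low}
\int\cos^{2L}\pi\alpha\;d\sigma(\alpha)\ll L^{-3/4}\log L
\qquad(L\geq2).
\end{equation}

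We may assume that $\vep<1/4$ and that $n$ is large. Put
$L=\lfloor n^{1/2-\vep}\rfloor$ and $R=\lceil4/\vep\rceil$, so that
$LR\leq n/2$. Consider the even trigonometric polynomial
\[\kappa(\alpha)=(1-\cos^{2L}\pi\alpha)^R
=\sum_{|j|\leq LR}\kappa_j\,e(j\alpha).\]
It satisfies $\sum_j\kappa_j=0$,
$0\leq\kappa(\alpha)\leq(\pi^2L\alpha^2)^R$ and
$0\leq1-\kappa(\alpha)\leq R\cos^{2L}\pi\alpha$. Write
\[C(n)=\int e(n\alpha)\bigl(1-\kappa(\alpha)\bigr)\,d\sigma(\alpha)
+\sum_j\kappa_j\,C(n+j).\]
By (\ref{low}) the integral is $O_\vep(n^{-3/8+\vep})$. Since
$Q_H\leq H$, formula (\ref{palm}) shows that the sum equals
\[\frac1\rho\sum_{H\geq n/2}\int_{-1/2}^{1/2}
\kappa(\alpha)\,e(-n\alpha)\,\E\,e(\alpha Q_H)\,d\alpha .\]
By Lemma~\ref{fourier} we have
$|\E\,e(\alpha Q_H)|\leq4\exp(-\alpha^2H^{(1-\vep)/2})$ for large $H$.
So the $H$-th integral is
\[\ll_\vep\bigl(LH^{-(1-\vep)/2}\bigr)^R\ll_\vep H^{-R\vep/2}
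\leq H^{-2},\]
and the sum is $O_\vep(1/n)$. The theorem follows.
\end{proof}

\end{document}
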